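\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\nb}{\bar n}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Finding Forbidden Minors in Arbitrary Graphs\\ with $O(\sqrt n)$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that more than $\eps n$ edges must be deleted from an $n$-vertex graph to make it planar, or more generally $H$-minor-free. How much of the graph must one read to exhibit a forbidden minor? For graphs of bounded degree, Benjamini, Schramm, and Shapira [STOC '08] conjectured that $O(\sqrt n)$ adjacency-list queries suffice, and Kumar, Seshadhri, and Stolman [FOCS '18] achieved $n^{1/2+o(1)}$. Without a degree bound, Czumaj et al.\ [RSA '14] showed how to find a cycle with $\widetilde O(\sqrt n)$ queries. To our knowledge, no sublinear bound was known in this setting even for planarity.

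We settle the problem for arbitrary graphs: for every fixed $H$ and $\eps$, $O(\sqrt n)$ queries suffice, which is optimal. The same bound holds for every monotone property that excludes a minor. The algorithm only performs random walks and random local searches. Its analysis builds on the stochastic connectors that Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik introduced for computing separators. We show that either suitably reweighted random walks form such a connector at some degree scale, or the graph is close to having polylogarithmic treedepth. In the second case, it has many forbidden subgraphs of size $\poly(\log\log n)$, and local search finds one.
\end{abstract}

\section{Introduction}

Planarity can be decided in linear time~\cite{HT74}, and a Kuratowski subgraph of a nonplanar graph can be extracted in the same time~\cite{Wil84}. Property testing asks whether one can do better when the input is far from planar. The algorithm is given the number $n$ of vertices of a simple graph $G=(V,E)$. A \emph{query} asks for the degree of a vertex, or for its $i$th neighbor. We write $m=|E|$.

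A graph property $\cP$ is \emph{monotone} if it is closed under taking subgraphs. We say that $G$ is \emph{$\eps$-far} from $\cP$ if no deletion of at most $\eps n$ edges puts it in $\cP$. A \emph{witness} is a set $F\subseteq E$ with $(V,F)\notin\cP$. A \emph{one-sided tester} never rejects a member of $\cP$, and rejects every $\eps$-far graph with probability at least $2/3$. Thus, an algorithm that finds witnesses in $\eps$-far graphs is a one-sided tester. For $H$-minor-freeness, finding a witness means finding an $H$-minor.

\begin{question}\label{q:main}
Given an arbitrary graph that is $\eps$-far from being $H$-minor-free, can one find an $H$-minor with $o(n)$ queries? What is the optimal number of queries?
\end{question}

Most work on this question assumes that the maximum degree is a constant. Under this assumption, Benjamini, Schramm, and Shapira~\cite{BSS10} gave constant-query testers with \emph{two-sided} error, which do not produce a minor, and conjectured that $O(\sqrt n)$ queries suffice for one-sided error. Czumaj, Goldreich, Ron, Seshadhri, Shapira, and Sohler~\cite{CGR14} proved that $\Omega(\sqrt n)$ queries are necessary whenever $H$ contains a cycle, and gave algorithms for forests and cycles. Fichtenberger, Levi, Vasudev, and W\"otzel~\cite{FLVW18} handled outerplanarity. The first result for all $H$ was the following.

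\begin{theorem}[Kumar, Seshadhri, and Stolman~\cite{KSS18}]\label{thm:KSS}
Fix $H$, $d$, and $\eps>0$. In a graph of maximum degree $d$ that is $\eps$-far from being $H$-minor-free, an $H$-minor can be found with probability at least $2/3$ in time $n^{1/2+o(1)}$.
\end{theorem}

Much less is known in the general model~\cite{PR02,KKR04}, where degrees are unrestricted. Cycles, that is, $K_3$-minors, can be found with $\widetilde O(\sqrt n)$ queries~\cite{CGR14}, by a reduction to a variant of bipartiteness. We know of no sublinear one-sided tester for planarity. Table~\ref{tab} collects the known bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l}
Property & Input graph & Queries & Reference\\\hline
No $H$-minor, $H$ a forest & bounded degree & $O(1)$ & \cite{CGR14}\\
No $H$-minor, $H$ a cycle & bounded degree & $\widetilde O(\sqrt n)$ & \cite{CGR14}\\
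Outerplanar & bounded degree & $\widetilde O(n^{2/3})$ & \cite{FLVW18}\\
No $H$-minor, any $H$ & bounded degree & $n^{1/2+o(1)}$ & \cite{KSS18}\\
Any monotone property & promised to exclude a minor & $O(1)$ & \cite{EN22}\\\hline
No $K_3$-minor & arbitrary & $\widetilde O(\sqrt n)$ & \cite{CGR14}\\
No $H$-minor, any $H$ & arbitrary & $O(\sqrt n)$ & Theorem~\ref{thm:main}
\end{tabular}
\caption{One-sided testers, for a fixed property and fixed $\eps$.}\label{tab}
\end{table}

There are three obstacles to removing the degree bound. First, the usual degree reduction, which splits a vertex into a connected gadget~\cite{KKR04}, can create minors that the input does not have. Second, the bounded-degree testers rely on cutting a minor-free graph into small components by deleting few edges, and this is impossible already for a star. Third, a minor is assembled from disjoint paths, whereas a single vertex of high degree may lie on almost all random walks.

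\subsection{Our Contribution}

We resolve Question~\ref{q:main} up to a constant factor, for a larger family of properties.

\begin{theorem}\label{thm:main}
Let $\cP$ be a monotone property whose members are all $K_h$-minor-free, and let $0<\eps\le1$. There is a randomized algorithm that makes $O(\sqrt n)$ queries to an arbitrary $n$-vertex graph $G$ and, if $G$ is $\eps$-far from $\cP$, outputs a witness with probability at least $2/3$. For $n\ge n_0(\cP,h,\eps)$, the number of queries is at most $\poly(h/\eps)\sqrt n$.
\end{theorem}

The theorem covers every proper minor-closed property, as well as properties such as being planar and $3$-colorable. For graphs without isolated vertices, it also applies when distance is measured relative to $m$. Its bounded-degree case has the query bound conjectured in~\cite{BSS10}. We have not optimized the polynomial, and the threshold $n_0$ is very large.

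The algorithm outputs all the edges that it has seen, and any recognition algorithm can be run on them. Hence a Kuratowski subgraph of a graph that is $\eps$-far from planar can be found, with probability at least $2/3$, in expected \emph{time} $O(\sqrt n)$. For general $H$, the almost-linear minor algorithm of Korhonen, Pilipczuk, and Stamoulis~\cite{KPS24} gives time $n^{1/2+o(1)}$.

The query bound is tight. For $H$-minor-freeness where $H$ contains a cycle, this is the lower bound of~\cite{CGR14}. In fact, it is tight for every $\cP$ as above that contains all edgeless graphs. A clique on $\lceil15h\sqrt n\rceil$ random vertices, with all other vertices isolated, is $\eps$-far from $\cP$ for large $n$, and it takes $\Omega(\sqrt n/h)$ queries to hit it.

\subsection{Technical Ideas}

Our starting point is the linear-time separator algorithm of Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik~\cite{BKLLM26}. They reweight each vertex according to how likely a random path is to contain it. If a decomposition procedure keeps failing, then the weights force independent random paths to be disjoint with good probability. They call the resulting object a \emph{stochastic connector}, and sample a clique minor from it. We prove a dichotomy of the same kind, between a decomposition and a connector. Their connector consists of nearly spanning trees, so we need a different one that can be sampled without reading the graph.

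\paragraph{One degree scale at a time.}
For each power of two $D$, we run random walks that refuse to enter vertices of degree above $D$, and we observe them only on the set $V_D$ of vertices with degree in $(D/2,D]$. The observed chain is symmetric. Moreover, no vertex that the walk can enter carries more traffic than a vertex of $V_D$. We will use this to bound intersections at \emph{all} vertices in terms of the observed chain alone.

Suppose that small sets expand in a large part of the observed chain. Then a short walk is likely to pass through $h^2$ \emph{hubs} with two properties. Long walks from different hubs end in nearly the same distribution, and yet two such walks are unlikely to meet. By the first property, among walks of total length $O(\sqrt n)$ from two hubs, some pair does meet. We cannot use just any such pair, since pairs that meet may be concentrated on a few popular vertices. We therefore weight each meeting point inversely to its popularity. A pair selected according to these weights inherits the second property, and we obtain a connector.

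\paragraph{When no scale expands.}
In this case, deleting a few edges leaves treedepth $t=\poly(\log n)$. A subgraph with $\ell$ edges that has many edge-disjoint copies in such a graph can be found with about $t^{\poly(\ell)}$ queries. This is useful only if $\ell$ is well below $\log n$. We prove that a graph of treedepth $t$ either has a $K_h$-minor on $\poly(\log t)$ vertices, or is close to having treedepth $\poly(\log t)$. Iterating this statement gives many witnesses with $\ell=\poly(\log\log n)$, and $n^{o(1)}$ queries find one.

\subsection{Other Related Work}

Random walks entered property testing with the bipartiteness tester of Goldreich and Ron~\cite{GR99}. Observing a walk on a subset of vertices is a tool in~\cite{GR99,KPS13,KSS18}, and the plan of joining hubs by colliding walks is that of~\cite{KSS18}. Our Lemma~\ref{lem:smooth} is a version of the entropy method of~\cite{BDKY15}. Fei and Rubinfeld~\cite{FR26} recently used square roots of walk distributions in a related way, to test bipartiteness with $O(\sqrt n\log n)$ queries. Second-moment estimates for intersections of walks are classical; see~\cite{LPS03}.

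For inputs that are \emph{promised} to exclude a minor, Czumaj and Sohler~\cite{CS19} and Esperet and Norin~\cite{EN22} gave constant-query testers. Section~\ref{sec:search} is a quantitative form of their exchange argument, and our use of well-quasi-ordering follows~\cite{EN22}. Minor-free graphs are known to be close to bounded treedepth; see~\cite{DS20}. Lemma~\ref{lem:reduce} needs only \emph{small} minors to be absent. Its proof grows a clique minor as in~\cite{AST90,PRS94}, by a nested recursion similar in spirit to~\cite{Dvo20,HLMR25}.

\section{Stochastic Connectors from Random Walks}\label{sec:connector}

Throughout, $h\ge3$ and $k=h^2$. A \emph{$K_h$-model} consists of $h$ disjoint, connected, pairwise adjacent vertex sets. We use the following variant of the notion from~\cite{BKLLM26}.

\begin{definition}\label{def:connector}
A \emph{stochastic connector} on vertices $u_1,\dots,u_k$ is a family of jointly distributed random subgraphs $C_e$, indexed by the pairs $e=\{i,j\}\subseteq[k]$. Each $C_e$ is either empty, or connected and contains $u_i$ and $u_j$. We require that
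\begin{enumerate}
\item $\Pr[C_e\text{ is empty}]\le 1/(6k)$ for every $e$, and
\item $\Pr[C_e\text{ and }C_{e'}\text{ share a vertex}]\le1/(5k^2)$ whenever $e\cap e'=\emptyset$.
\end{enumerate}
\end{definition}

The next proof is the argument of~\cite{BKLLM26}, which uses the almost-embeddings of Korhonen and Lokshtanov~\cite{KL24}.

\begin{lemma}\label{lem:minor}
With probability at least $1/2$, the union of the subgraphs of a stochastic connector contains a $K_h$-minor.
\end{lemma}
\begin{proof}
Subdivide every edge of $K_h$ twice. The resulting graph $J$ has $k$ vertices, which we identify with $[k]$, and at most $3k/2$ edges. With probability at least $1-\frac14-\frac9{40}>\frac12$, all $C_e$ with $e\in E(J)$ are nonempty, and disjoint edges of $J$ receive disjoint subgraphs. Assume this happens.

For a vertex $a$ of $K_h$, let $A_a$ be the union of the $C_e$ over the edges $e$ of $J$ at $a$. These subgraphs are connected and pairwise disjoint. The subgraph assigned to the middle edge between $a$ and $b$ meets $A_a$ and $A_b$. It avoids every other $A_c$ and the subgraphs of all other middle edges. Take a minimal $A_a$--$A_b$ path in it, and add its interior to $A_a$. Doing so for all $a<b$ gives a $K_h$-model.
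\end{proof}

\paragraph{The walk at scale $D$.}
Fix a power of two $D\ge1$, a number $M\ge m$, and $\eta\in(0,1]$. Set
\begin{equation}\label{eq:params}
\nb=\frac{4M}{D},\qquad T=\left\lceil\frac{2^{57}h^{12}}{\eta^{17}}\right\rceil,\qquad
\alpha=\frac{\eta^4}{2^{14}T^2\ln n},\qquad N=\left\lceil T\bigl(1+\alpha\sqrt{\nb}\bigr)\right\rceil .
\end{equation}
Degrees always refer to $G$. Let $V_D=\{v:D/2<\deg v\le D\}$. In the subgraph induced by the vertices of degree at most $D$, let $G_D$ be the union of the components that meet $V_D$. For $z\in V(G_D)$, let $d(z)=D$ if $z\in V_D$, and $d(z)=\deg z$ otherwise.

A \emph{step} from $z$ picks $i\in[d(z)]$ uniformly. It moves to the $i$th neighbor of $z$ if that neighbor exists and has degree at most $D$, and stays at $z$ otherwise. A step costs $O(1)$ queries. The walk is reversible with respect to $\omega(z)=d(z)/D$, and
\begin{equation}\label{eq:omega}
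\omega(z)\le1,\qquad |V_D|\le\sum_{z\in V(G_D)}\omega(z)\le\sum_z\frac{2\deg z}{D}\le\nb .
\end{equation}
Let $\nu_z$ be the distribution of the first vertex of $V_D$ on the walk from $z$; for $z\in V_D$, this vertex is $z$.

An \emph{excursion} from $x\in V_D$ runs the walk until the first positive time at which it is in $V_D$. Let $P(x,y)$ be the probability that it ends at $y$. Reversing trajectories shows that $P$ is a symmetric stochastic matrix on $V_D$. It also shows that, counting the first position of an excursion but not the last,
\begin{equation}\label{eq:visits}
\E[\text{number of visits to $z$ in an excursion from $x$}]=\omega(z)\,\nu_z(x).
\end{equation}

A \emph{probe} from $x\in V_D$ repeats the following: stop with probability $\alpha$, and otherwise make an excursion. For a probe $W$ and $y\in V_D$, let $L_W(y)$ be the number of times $W$ is at $y$, and let $|W|=\sum_{y\in V_D}L_W(y)$. Then $|W|$ is geometric, so $\E[(\alpha|W|)^2]\le2$. Define
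\[
g=\sum_{s\ge0}(1-\alpha)^sP^s=\bigl(I-(1-\alpha)P\bigr)^{-1},\qquad g_x=g(x,\cdot),\qquad \pi_x=\alpha g_x .
\]
The matrix $g$ is symmetric and positive definite. A probe from $x$ satisfies $\E[L_W(y)]=g(x,y)$, and its last vertex has distribution $\pi_x$. Finally, let $\Gamma(x,y)$ be the probability that independent probes from $x$ and $y$ share a vertex of $G$, whether in $V_D$ or not.

The main result of this section says when probes contain a connector.

\begin{lemma}\label{lem:link}
Let $U\subseteq V_D$ satisfy $\sum_{y\in U}g(x,y)^2\le18\eta^{-4}$ for all $x\in U$. Let $u_1,\dots,u_k\in V_D$ satisfy, for all $i\ne j$,
\begin{equation}\label{eq:hubs}
\sum_{x\in U}\min\{\pi_{u_i}(x),\pi_{u_j}(x)\}\ge\frac\eta4
\qquad\text{and}\qquad
\Gamma(u_i,u_j)\le\frac{\eta^8}{2^{40}h^8}.
\end{equation}
Launch $N$ probes from each $u_i$, all independently. With probability at least $1/2$, their union contains a $K_h$-minor.
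\end{lemma}
\begin{proof}
By Lemma~\ref{lem:minor}, it suffices to select a stochastic connector from the probes. Fix $e=\{i,j\}$, and write $u=u_i$, $v=u_j$, and $\varphi=\max\{\pi_u,\pi_v\}$. Give each $x\in U$ the weight
\[
w(x)=\frac1{\max\{1,\ \nb\varphi(x)\}},\qquad\text{so that}\qquad w(x)\le1\quad\text{and}\quad\nb\,w(x)\varphi(x)\le1 .
\]
For independent probes $W$ from $u$ and $W'$ from $v$, define
\[
\kappa(W,W')=\alpha^2\nb\sum_{x\in U}w(x)L_W(x)L_{W'}(x).
\]
If $\kappa>0$, then the two probes meet.

\emph{Moments.} Let $\mu=\E[\kappa]=\nb\sum_{x\in U}w(x)\pi_u(x)\pi_v(x)$, and let $\psi=\min\{\pi_u,\pi_v\}$. The contribution of $x$ to $\mu$ is $\psi(x)\min\{1,\nb\varphi(x)\}$. Since $|U|\le\nb$, the vertices with $\psi(x)<\eta/(8\nb)$ have total $\psi$-mass at most $\eta/8$. The others have mass at least $\eta/8$ by~\eqref{eq:hubs}. Hence $\mu\ge\eta^2/64$. Next,
\begin{equation}\label{eq:cond}
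\E[\kappa\mid W]=\alpha\sum_{x\in U}\nb\,w(x)\pi_v(x)L_W(x)\le\alpha|W|,
\end{equation}
and symmetrically for $W'$. By the Markov property, $\E[L_W(x)L_W(y)]\le(g_u(x)+g_u(y))\,g(x,y)$. Therefore,
\begin{align*}
\E[\kappa^2]&\le\alpha^2\nb^2\sum_{x,y\in U}w(x)w(y)\,g(x,y)^2\bigl(\varphi(x)+\varphi(y)\bigr)^2\\
&\le4\alpha^2\nb^2\sum_{x\in U}w(x)\varphi(x)^2\sum_{y\in U}g(x,y)^2
\ \le\ 144\,\eta^{-4}\alpha^2\nb ,
\end{align*}
where the last step uses $\nb w\varphi\le1$ and $\sum_x\varphi(x)\le2$.

\emph{Selection.} Let $Z$ be the average of $\kappa$ over the $N^2$ pairs of probes launched from $u_i$ and $u_j$. Two such pairs are independent unless they share a probe. Thus, by~\eqref{eq:cond} and~\eqref{eq:params},
\[
\operatorname{Var}(Z)\le\frac{\E[\kappa^2]}{N^2}+\frac4N\le\frac{144\eta^{-4}}{T^2}+\frac4T\le\frac5T .
\]
If $Z<\mu/2$, let $C_e$ be empty. By Chebyshev's inequality, this has probability at most $20/(T\mu^2)\le1/(6k)$. Otherwise, using fresh randomness, select one pair with probability proportional to $\kappa$, and let $C_e$ be the union of its two probes.

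\emph{Collisions.} Let $W^*$ be the selected probe from $u_i$. A pair is selected with conditional probability at most $2\kappa/(N^2\mu)$. So, for every nonnegative function $f$ of a probe, \eqref{eq:cond} gives
\begin{equation}\label{eq:dom}
\E\bigl[f(W^*)\one_{C_e\ne\emptyset}\bigr]\le\frac2\mu\,\E[\kappa f(W)]\le\frac{2^7}{\eta^2}\,\E\bigl[\alpha|W|f(W)\bigr].
\end{equation}
The same holds at $u_j$. For disjoint $e$ and $e'$, the two selections are independent. Fix $i\in e$ and $i'\in e'$, and let $W,W''$ be independent probes from $u_i,u_{i'}$. Applying~\eqref{eq:dom} twice and then Cauchy--Schwarz, the selected probes from $u_i$ and $u_{i'}$ exist and meet with probability at most
\[
\frac{2^{14}}{\eta^4}\,\E\bigl[\alpha|W|\cdot\alpha|W''|\cdot\one_{W\text{ meets }W''}\bigr]
\le\frac{2^{15}}{\eta^4}\sqrt{\Gamma(u_i,u_{i'})}\le\frac1{32k^2}.
\]
There are four choices of $(i,i')$, so the second condition of Definition~\ref{def:connector} holds.
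\end{proof}

The set $U$, the weights, and the selection appear only in the analysis. The algorithm just keeps all the probes.

\section{Finding Witnesses}\label{sec:main}

We now prove Theorem~\ref{thm:main}. If $n<n_0$, we read the whole graph, so assume that $n$ is large. We also assume that the empty set is not a witness, as otherwise there is nothing to do.

We need a rough estimate of $m$. Feige~\cite{Fei06} showed that $O(\sqrt{n/d_0})$ degree queries approximate the average degree within a factor of $3$, with probability at least $2/3$, provided that it is at least $d_0$. Taking a median of several runs, $O(\sqrt{n/\eps})$ queries give a number $M\ge\eps n$ such that, if $m>\eps n$, then with probability at least $0.99$,
\begin{equation}\label{eq:M}
\eps n<m\le M\le9m .
\end{equation}
Put $\sigma=\eps/(1000h^2)$ and $D_0=\sigma M/(4n)$. A \emph{scale} is a power of two $D\ge1$ with $D_0<D<2n$. At scale $D$ we use the parameters~\eqref{eq:params} with
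\[
\eta=\eta_D=\Bigl(\frac{\sigma}{200\,r_D^2}\Bigr)^2,\qquad\text{where}\qquad
r_D=1+\min\Bigl\{\log_2\frac D{D_0},\ \Bigl|\log_2\frac D{\sqrt M}\Bigr|\Bigr\}.
\]
Probes are most expensive near $D_0$, and starting vertices are most expensive near $\sqrt M$. We allow the largest error at these two places, which avoids logarithmic factors. At most three scales share a value of $\lfloor r_D\rfloor$, so $\sum_Dr_D^{-2}<5$.

The procedure $\textsc{Sample}(D)$ tries to produce a vertex of $V_D$, in the manner of Eden and Rosenbaum~\cite{ER18}. If $D\le\sqrt M$, its candidate is a uniformly random vertex, and we put $p=1/n$. Otherwise, let $D'=\lceil8M/D\rceil$ and $p=D/(nD')$. The procedure picks $u\in V$ and $i\in[D']$ uniformly, and its candidate is the $i$th neighbor of $u$, if there is one. In both cases, it returns the candidate if it lies in $V_D$, and fails otherwise. Under~\eqref{eq:M},
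\begin{equation}\label{eq:sample}
p/4\le\Pr[\textsc{Sample}(D)\text{ returns }v]\le p\qquad\text{for every }v\in V_D .
\end{equation}
Indeed, in the second case at most $2m/D'\le D/4$ vertices have degree above $D'$, so $v$ has at least $D/4$ neighbors of degree at most $D'$.

\begin{center}
\fbox{\begin{minipage}{0.93\linewidth}
$\textsc{FindWitness}(G,h,\eps)$:
\begin{enumerate}
\item \emph{Local search.} Repeat $\lceil n^{1/4}\rceil$ times: start with an empty list, and make $\lceil\ln n\rceil$ moves. With probability $1/2$, a move appends a uniformly random vertex to the list. Otherwise, it picks a uniformly random entry of the list and appends a uniformly random neighbor of it, if possible.
\item Compute the estimate $M$.
\item \emph{Random walks.} For each scale $D$, call $\textsc{Sample}(D)$ exactly $\lceil320/(\eta p\nb)\rceil$ times. Whenever it returns a vertex $X_0$:
\begin{enumerate}
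\item make $T-1$ consecutive excursions from $X_0$, ending at $X_1,\dots,X_{T-1}$;
\item for each $0\le i<T$, launch $N$ independent probes from $X_i$.
\end{enumerate}
\item Output all the edges seen.
\end{enumerate}
\end{minipage}}
\end{center}

For the analysis, we define the \emph{core} of a scale. Write $P(A,B)=\sum_{x\in A,y\in B}P(x,y)$. Start with $U=V_D$. As long as some nonempty $S\subseteq U$ has $|S|\le\alpha^{-4}$ and $P(S,U\setminus S)\le\eta|S|$, remove such a set from $U$. The final set $U$ is the core. The scale is \emph{expanding} if $|U|\ge\eta\nb$.

An \emph{elimination forest} of a graph is a rooted forest on its vertices in which every edge of the graph joins an ancestor to a descendant. The \emph{treedepth} is the least height of such a forest, counted in vertices. The following lemma is proved in Section~\ref{sec:local}.

\begin{lemma}\label{lem:local}
Fix $\cP,h,\eps$ and a constant $c$. Let $n$ be sufficiently large, and assume~\eqref{eq:M}. Suppose that $G$ has a spanning subgraph $G'$ of treedepth at most $(\ln n)^c$ that cannot be put in $\cP$ by deleting at most $\sigma M/2$ edges. Then the edges seen in Step~1 form a witness with probability at least $0.99$.
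\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:queries} below bounds the expected number of queries in Step~3 by $\poly(h/\eps)\sqrt n$, under~\eqref{eq:M}. We abort Step~3 if it exceeds $100$ times this bound. The claimed query complexity then holds on every input.

Let $G$ be $\eps$-far from $\cP$, and let $\Delta>\eps n$ be the least number of edge deletions that put it in $\cP$. Then~\eqref{eq:M} holds with probability at least $0.99$; assume it does. A $K_h$-minor-free graph has fewer than $100h^2n$ edges (see, e.g., \cite[Lemma~4]{BKLLM26}). Hence $m\le\Delta+100h^2n\le101h^2\Delta/\eps$, and so $\Delta>\sigma M$.

If some scale is expanding, then by Lemma~\ref{lem:expanding}, Step~3 sees a $K_h$-minor with probability at least $0.99$ when run to completion. It is aborted with probability at most $0.01$, and a $K_h$-minor yields a witness. If no scale is expanding, then Lemma~\ref{lem:treedepth} deletes at most $\sigma M/2$ edges and leaves a graph $G'$ to which Lemma~\ref{lem:local} applies. In both cases, the total failure probability is at most $0.03$.
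\end{proof}

\subsection{Correctness}

We assume~\eqref{eq:M}, and fix a scale $D$ with core $U$. For $f\colon V_D\to\mathbb R$, write $\|f\|_U^2=\sum_{x\in U}f(x)^2$. We use the symmetric form
\begin{equation}\label{eq:form}
\cE(f,f')=\ip f{g^{-1}f'}=\frac{1-\alpha}2\sum_{x,y}P(x,y)\bigl(f(x)-f(y)\bigr)\bigl(f'(x)-f'(y)\bigr)+\alpha\ip f{f'} .
\end{equation}
We first turn the expansion of the core into bounds on intersections.

\begin{lemma}\label{lem:core}
The core satisfies:
\begin{enumerate}
\item[(a)] $\sum_{y\in U}g(x,y)^2\le18\eta^{-4}$ for every $x\in U$;
\item[(b)] $\sum_{x,y\in U}g(x,y)\Gamma(x,y)\le2^7\eta^{-6}\nb$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi\ge0$ be supported on at most $\alpha^{-4}$ vertices. Each set $S=\{x\in U:\psi(x)^2>r\}$ with $r>0$ has $P(S,U\setminus S)\ge\eta|S|$. Integrating over $r$ and applying Cauchy--Schwarz,
\[
\eta\|\psi\|_U^2\le\frac12\sum_{x,y\in U}P(x,y)\bigl|\psi(x)^2-\psi(y)^2\bigr|
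\le\Bigl(\frac{\cE(\psi,\psi)}{1-\alpha}\cdot2\|\psi\|_U^2\Bigr)^{1/2}.
\]
As $\alpha\le1/2$, we get $\cE(\psi,\psi)\ge\frac{\eta^2}4\|\psi\|_U^2$.

Now let $f\ge0$ be supported on $U$, with $\|f\|_1\le1/\alpha$. Then $\|gf\|_1\le\alpha^{-2}$, so $\psi=\max\{gf-\alpha^2,0\}$ is supported on at most $\alpha^{-4}$ vertices. Comparing the terms of~\eqref{eq:form} one by one gives $\cE(\psi,\psi)\le\cE(\psi,gf)$. Thus
\[
\tfrac{\eta^2}4\|\psi\|_U^2\le\cE(\psi,gf)=\ip\psi f\le\|\psi\|_U\|f\|_U .
\]
Since $(gf)^2\le\psi^2+2\alpha^2gf$ pointwise, it follows that
\begin{equation}\label{eq:operator}
\|gf\|_U^2\le16\eta^{-4}\|f\|_U^2+2 .
\end{equation}
Taking $f=\one_{\{x\}}$ proves (a). Taking $f=g_x\one_U$ with $x\in U$, and using (a), gives $\|gf\|_U\le18\eta^{-4}$. Hence
\begin{equation}\label{eq:triangle}
\ip f{gf}\le(18\eta^{-4})^{3/2}\le2^7\eta^{-6}.
\end{equation}

For $z\in V(G_D)$, let $f_z=(g\nu_z)\one_U$. This function records the expected numbers of visits to the vertices of $U$ by a probe whose start has distribution $\nu_z$. Conditioning on the first visit to $U$ expresses $f_z$ as a convex combination of $0$ and the functions $g_x\one_U$ with $x\in U$. The map $f\mapsto\ip f{gf}$ is convex, so $f_z$ satisfies~\eqref{eq:triangle}.

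By~\eqref{eq:visits}, a probe from $x\in U$ visits $z$ with probability at most $\sum_yg(x,y)\omega(z)\nu_z(y)=\omega(z)f_z(x)$. A union bound over $z$ gives
\[
\sum_{x,y\in U}g(x,y)\Gamma(x,y)\le\sum_z\omega(z)^2\ip{f_z}{gf_z}\le2^7\eta^{-6}\nb ,
\]
by~\eqref{eq:omega}. The last step needs $\omega\le1$, which is why the walk avoids degrees above $D$.
\end{proof}

The second ingredient needs no expansion. It is proved in Appendix~\ref{app:smooth}.

\begin{lemma}\label{lem:smooth}
$\sum_{x,y\in V_D}P(x,y)\,\|\pi_x-\pi_y\|_1\le2|V_D|\sqrt{\alpha\ln n}$.
\end{lemma}

\begin{lemma}\label{lem:expanding}
If $D$ is expanding, then the probes launched at scale $D$ contain a $K_h$-minor with probability at least $0.99$.
\end{lemma}
\begin{proof}
Let $A=\{x\in U:\pi_x(U)<\eta/2\}$. The matrix $\alpha g$ is positive definite and fixes the constant vectors. Hence
\[
|A|^2/|V_D|\le\ip{\one_A}{\alpha g\one_A}\le\eta|A|/2 .
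\]
Thus $|A|\le\eta\nb/2$, and $U'=U\setminus A$ has at least $\eta\nb/2$ vertices.

Consider the measure $\Q=\nb^{-1}\sum_{v\in V_D}\Pr[\,\cdot\mid X_0=v]$ on trajectories $(X_0,\dots,X_{T-1})$. Its total mass is at most $1$. Since $P$ is doubly stochastic, $\Q(X_i=x)=1/\nb$ for all $i$ and $x$. Define
\[
I=\{i:X_i\in U'\},\qquad
Y_1=\sum_{i<T-1}\|\pi_{X_i}-\pi_{X_{i+1}}\|_1,\qquad
Y_2=\sum_{i,j\in I,\ i\ne j}\Gamma(X_i,X_j).
\]
We bound these three quantities.
\begin{itemize}
\item The $\Q$-integral of $|I|$ is at least $\eta T/2$, and $|I|\le T$. So $\Q(|I|\ge\eta T/4)\ge\eta/4$.
\item By Lemma~\ref{lem:smooth}, the integral of $Y_1$ is at most $2T\sqrt{\alpha\ln n}=\eta^2/64$. So $\Q(Y_1>\eta/4)\le\eta/16$.
\item Since $\alpha T\le1/2$, we have $\sum_{s<T}P^s\le2g$ entrywise. By Lemma~\ref{lem:core}(b), the integral of $Y_2$ is at most
\[
\frac{4T}{\nb}\sum_{x,y\in U}g(x,y)\Gamma(x,y)\le2^9\eta^{-6}T .
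\]
So $\Q(Y_2>2^{13}\eta^{-7}T)\le\eta/16$.
\end{itemize}
Therefore, a set of trajectories of measure at least $\eta/8$ has $|I|\ge\eta T/4$, $Y_1\le\eta/4$, and $Y_2\le2^{13}\eta^{-7}T$. Fix such a trajectory. For $i,j\in I$,
\[
\sum_{x\in U}\min\{\pi_{X_i}(x),\pi_{X_j}(x)\}\ge\pi_{X_i}(U)-Y_1\ge\eta/4 .
\]
For a uniformly random $k$-element subset of $I$, the expected sum of $\Gamma(X_i,X_j)$ over its pairs is at most
\[
\frac{k^2}{|I|^2}\,Y_2\le\frac{2^{17}h^4}{\eta^9T}\le\frac{\eta^8}{2^{40}h^8}.
\]
So some $k$ of the $X_i$ satisfy~\eqref{eq:hubs}. By Lemmas~\ref{lem:link} and~\ref{lem:core}(a), their probes contain a $K_h$-minor with probability at least $1/2$.

By~\eqref{eq:sample}, each call of $\textsc{Sample}(D)$ thus leads to a $K_h$-minor with probability at least $(p\nb/4)(\eta/8)/2=\eta p\nb/64$. All calls fail to do so with probability at most $e^{-5}<0.01$.
\end{proof}

When the cores are small, we convert the cuts in the observed chains into cuts in $G$.

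\begin{lemma}\label{lem:treedepth}
If no scale is expanding, then deleting at most $\sigma M/2$ edges from $G$ leaves a graph $G'$ of treedepth $\poly(h\log n/\eps)$.
\end{lemma}
\begin{proof}
Fix a scale $D$. Partition $V_D$ into the sets removed while constructing the core $U$, and the singletons of $U$. Every part $S$ has at most $\alpha^{-4}$ vertices, and
\[
\sum_SP(S,V_D\setminus S)\le2\eta|V_D|+|U|\le3\eta\nb .
\]
Let $f_S(z)=\nu_z(S)$ for $z\in V(G_D)$. This function equals $\one_S$ on $V_D$. At every other vertex, it equals its average over the neighbors in $G_D$. Summing by parts over $G_D$,
\[
\sum_{zz'\in E(G_D)}\bigl(f_S(z)-f_S(z')\bigr)^2=\sum_{z\in S}\ \sum_{z':\,zz'\in E(G_D)}\bigl(1-f_S(z')\bigr)=D\cdot P(S,V_D\setminus S).
\]
The sum of these quantities over all parts is at most $3\eta\nb D=12\eta M$.

Choose $\theta\in[1/2,1)$ uniformly, and let $Z_S=\{z:f_S(z)>\theta\}$. Delete every edge of $G_D$ that leaves some $Z_S$. An edge $zz'$ leaves $Z_S$ with probability at most $2|f_S(z)-f_S(z')|$. This probability is zero unless $f_S$ exceeds $1/2$ at $z$ or $z'$, which happens for at most two parts. By Cauchy--Schwarz, some $\theta$ deletes at most $2\sqrt{2m\cdot12\eta M}\le10\sqrt\eta\,M$ edges. Since $Z_S\cap V_D=S$, each remaining component of $G_D$ has at most $\alpha^{-4}$ vertices of $V_D$.

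Do this at every scale. It costs at most $\sum_D\sigma M/(20r_D^2)\le\sigma M/4$ edges. Also delete all edges at vertices of degree at most $D_0$, which costs at most $nD_0=\sigma M/4$. Let $G'$ be the resulting graph. Each of its non-isolated vertices lies in $V_D$ for some scale $D$.

Let $G'_{\le D}$ be the subgraph of $G'$ induced by the vertices of degree at most $D$ in $G$. Removing at most $\alpha^{-4}$ vertices from each component of $G'_{\le D}$ leaves $G'_{\le D/2}$. By induction, the treedepth of $G'$ is at most $1$ plus the sum of $\alpha^{-4}$ over the scales. There are $O(\log n)$ scales and $r_D=O(\log n)$, so the bound follows from~\eqref{eq:params}.
\end{proof}

\subsection{Query Complexity}

\begin{lemma}\label{lem:queries}
Under~\eqref{eq:M}, Step~3 makes $\poly(h/\eps)\sqrt n$ queries in expectation.
\end{lemma}
\begin{proof}
Fix a scale $D$. If $D\le\sqrt M$, then $p\nb=4M/(nD)<16/\sigma$. Otherwise, $p\nb=4M/(nD')\le D/(2n)<1$. Using $M\ge\eps n$ and the definition of $r_D$, in both cases
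\begin{equation}\label{eq:decay}
\frac1{p\nb}\le\frac{2n}{\sqrt M}\,2^{-(r_D-1)}+\frac n{4M}\le2\sqrt{\frac n\eps}\,2^{-(r_D-1)}+\frac1\eps,
\qquad
\sqrt{\nb}\le4\sqrt{\frac n\sigma}\,2^{-(r_D-1)/2}.
\end{equation}
The calls of \textsc{Sample} cost $O(1+1/(\eta p\nb))$ queries.

By~\eqref{eq:visits} and~\eqref{eq:omega}, the expected lengths of the excursions from all $x\in V_D$ add up to at most $\nb$. The matrix $P$ is doubly stochastic, and a probe stops independently of its position. Hence the expected numbers of steps in (a) and (b), summed over all $X_0\in V_D$, add up to at most $(T+TN/\alpha)\nb$. By~\eqref{eq:sample}, the expected number of steps at scale $D$ is at most
\[
\Bigl(\frac{320}\eta+p\nb\Bigr)\Bigl(T+\frac{TN}\alpha\Bigr)\le\poly(hr_D/\eps)\bigl(\ln n+\sqrt{\nb}\bigr).
\]
By~\eqref{eq:decay}, scale $D$ costs $\poly(hr_D/\eps)(\ln n+2^{-r_D/2}\sqrt n)$ in total. At most three scales share a value of $\lfloor r_D\rfloor$, and $r_D=O(\log n)$. The sum over all scales is therefore $\poly(h/\eps)(\poly(\log n)+\sqrt n)$.
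\end{proof}

\section{Graphs of Small Treedepth}\label{sec:local}

It remains to prove Lemma~\ref{lem:local}. We use two standard facts. Given an elimination forest, every connected subgraph has a unique vertex of least depth, its \emph{top}, which is an ancestor of all its other vertices. Also, a graph of treedepth $t$ has no path on $2^t$ vertices.

\subsection{Reduction to Small Witnesses}

We start with a low-diameter decomposition, proved in Appendix~\ref{app:ldd}.

\begin{lemma}\label{lem:ldd}
Let $J$ be a graph of treedepth at most $t$, and let $a\ge\max\{1,\ln t\}$ be an integer. There is a random set $X\subseteq V(J)$ that contains each vertex with probability at most $1/a$, such that every component of $J-X$, as a graph on its own, has radius at most $4a^2$.
\end{lemma}

\begin{lemma}\label{lem:reduce}
Let $J$ be a graph of treedepth at most $t$, and let $a\ge\max\{64,h,\ln t\}$ be an integer. Suppose that $J$ has no $K_h$-model with at most $a^{6^h}$ vertices. Then deleting at most $4|E(J)|/a$ edges reduces its treedepth to at most $a^{6^h}$.
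\end{lemma}
\begin{proof}
We run a random process on a family of disjoint connected vertex sets, called \emph{pieces}. Each piece carries a vertex set, its \emph{stack}. Initially, the pieces are the components of $J$, with empty stacks. We may \emph{discard} or \emph{lift} a subset $Y$ of a piece $C$. In both cases, $C$ is replaced by the components of $J[C\setminus Y]$, which inherit its stack. In a lift, $Y$ is first added to the stack. Thus, every outside neighbor of a piece is in its stack or has been discarded.

Suppose that no piece remains at the end, and that no stack ever has more than $s$ vertices. Hang each lifted set, as a path, below the last vertex of the stack that it joins. Two adjacent lifted vertices stay in one piece until one of them is lifted. So we obtain an elimination forest of height at most $s$ for the subgraph induced by the lifted vertices.

For $0\le j\le h$, set $a_j=a^{6^j}$ and $\rho_j=4a_j^2$. Let $s_h=0$ and $s_j=\rho_j(h+s_{j+1})$. Since $s_j+h\le a_j^3(s_{j+1}+h)$,
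\[
hs_0\le h^2a^{3(6^h-1)/5}\le a^{6^h}.
\]

We define a procedure $\textsc{Reduce}(C;B_1,\dots,B_j)$ for $0\le j<h$. Here $C$ is a piece, and $B_1,\dots,B_j$ form a $K_j$-model disjoint from $C$, with $|B_i|\le s_0$. Call a nonempty subset of $C$ \emph{full} if it is adjacent to every $B_i$. The \emph{local stack} of a piece consists of the vertices of its stack that were lifted during this call, including its nested calls. The procedure acts only on pieces inside $C$.
\begin{enumerate}
\item Discard the set given by Lemma~\ref{lem:ldd} for $J[C]$ and $a_j$.
\item In each full piece $K$, take a center $c$ and, for each $i$, a shortest path in $J[K]$ from $c$ to a neighbor of $B_i$. Lift $c$ together with these paths. This set is connected and full, and has at most $h\rho_j$ vertices.
\item Perform $\rho_j$ rounds. In a round, for each piece $C'$ that is full at its start, call
\[
\textsc{Reduce}(C';B_1,\dots,B_j,Q),
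\]
where $Q$ is the local stack of $C'$ at that time.
\item Discard all remaining full pieces.
\end{enumerate}
We prove by downward induction on $j$ that the procedure is well defined, and that:
\begin{enumerate}
\item[(i)] it leaves no full piece;
\item[(ii)] every local stack has at most $s_j$ vertices, and is either empty or connected and full;
\item[(iii)] it discards each vertex with probability at most $2/a_j$.
\end{enumerate}

If $j=h-1$, a set lifted in Step~2 would complete a $K_h$-model with at most $hs_0$ vertices. So no piece is full after Step~1, and all three claims hold.

Let $j<h-1$. Step~4 ensures (i). By induction, a nested call adds to $Q$ a set of at most $s_{j+1}$ vertices that is empty, or connected and adjacent to $Q$. So $Q$ stays connected and full, with at most $h\rho_j+\rho_js_{j+1}=s_j$ vertices. This proves (ii), and shows that the arguments of each nested call are valid.

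For (iii), condition on Step~1. Let $x$ lie in a full piece $K$ with center $c$, and fix a path $x=x_0,x_1,\dots,x_l=c$ in $J[K]$ with $l\le\rho_j$. We claim that if $x$ is discarded in Step~4, then some vertex of this path is discarded in Step~3.

Suppose not. For $0\le i\le\rho_j$, let $C_i$ be the piece containing $x$ after $i$ rounds, and let $Q_i$ be its local stack. Every $C_i$ is full, because it contains the last one. Let $l_i$ be the least index with $x_{l_i}\notin C_i$; it exists because $c$ was lifted. The vertex $x_{l_i}$ is adjacent to $C_i$ and has not been discarded, so it lies in $Q_i$. By (i) for the nested call, the full piece $C_{i+1}$ is not adjacent to $Q_i$. Hence $l_{i+1}<l_i$. This gives $\rho_j+1$ distinct integers in $[1,\rho_j]$, a contradiction.

Each vertex takes part in at most one nested call per round. So the probability that $x$ is discarded in Step~3 or~4 is at most
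\[
(\rho_j+1)\,\rho_j\cdot\frac2{a_{j+1}}\le\frac{64}{a_j^2}\le\frac1{a_j}.
\]
Step~1 contributes at most $1/a_j$, which proves (iii).

Finally, call \textsc{Reduce} with $j=0$ on each component of $J$. All pieces are full in these calls, so none remains. Deleting the edges at discarded vertices leaves treedepth at most $s_0$. By (iii), the expected number of these edges is at most $4|E(J)|/a$.
\end{proof}

To pass from bounded treedepth to bounded witnesses, we use Ding's theorem~\cite{Din92}: for every $q$, the graphs with no $q$-vertex path are well-quasi-ordered by the subgraph relation.

\begin{lemma}\label{lem:many}
In the setting of Lemma~\ref{lem:local}, $G'$ contains at least $\sigma M/(4\ell)$ pairwise disjoint witnesses with at most $\ell$ edges each, where $\ell=(\log\log n)^{O(1)}$. The implicit constant does not depend on $n$ or $G$.
\end{lemma}
\begin{proof}
Choose a constant $t^*$ with $\ln t^*\ge\max\{64,h,32/\sigma\}$, such that $\lceil\ln t\rceil^{6^h}\le\sqrt t$ for all $t>t^*$. By Ding's theorem, only finitely many subgraph-minimal graphs outside $\cP$ have treedepth at most $t^*$. Let $\ell^*$ bound their numbers of edges. Put
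\[
t_0=(\ln n)^c,\qquad\ell=\lceil\ln t_0\rceil^{6^h}+h^2+\ell^*.
\]
Take a maximal family of disjoint witnesses in $G'$ with at most $\ell$ edges each. Suppose it has fewer than $\sigma M/(4\ell)$ members. Deleting them removes at most $\sigma M/4$ edges, and leaves a graph $J$ with no witness of at most $\ell$ edges.

A $K_h$-model on $q$ vertices yields a witness with at most $q+h^2$ edges. So $J$ has no $K_h$-model on at most $\lceil\ln t_0\rceil^{6^h}$ vertices. While $t_i>t^*$, apply Lemma~\ref{lem:reduce} with $a=\lceil\ln t_i\rceil$, reducing the treedepth to at most $t_{i+1}=a^{6^h}\le\sqrt{t_i}$. Since $\ln t_i$ at least halves each time, the number of deleted edges is at most
\[
\sum_i\frac{4m}{\ln t_i}\le\frac{8m}{\ln t^*}\le\frac{\sigma M}4 .
\]
The final graph has treedepth at most $t^*$ and no witness with at most $\ell^*$ edges, so it belongs to $\cP$. We deleted at most $\sigma M/2$ edges from $G'$, a contradiction.
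\end{proof}

\subsection{Finding a Small Witness}\label{sec:search}

A search cannot follow a prescribed witness through a vertex of high degree. We show that it may switch from one witness to another at every step, because the elimination forest forces the required cycles to close.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Fix an elimination forest of $G'$ of height $t\le(\ln n)^c$, and take the witnesses from Lemma~\ref{lem:many}. Number the endpoints of the edges of each witness by $1,\dots,q$, where $q\le2\ell$. Its \emph{type} consists of the resulting graph on $[q]$ and the depths of these $q$ vertices. There are at most $(2\ell t)^{2\ell}$ types. Keep the witnesses of the most frequent type $(F,\dep)$, and view them as edge-disjoint embeddings $\phi$ of $F$ into $G'$.

As in color coding~\cite{AYZ95}, color $V$ randomly with the vertices of $F$. Keep the embeddings in which $\phi(a)$ has color $a$ for all $a$. For some coloring, at least $4\beta M$ embeddings remain, where
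\[
\beta=\frac\sigma{16\ell}\,(4\ell^2t)^{-2\ell}.
\]
While some vertex $v$ is used by at least one, but fewer than $\beta\deg v$, of the embeddings, drop those that use it. At most $2\beta m$ are dropped, so at least $2\beta M$ survive.

Call $v$ an \emph{$a$-vertex} if $v=\phi(a)$ for a surviving $\phi$. We make two observations.
\begin{itemize}
\item Let $v$ be an $a$-vertex, and let $ab\in E(F)$. With probability at least $\beta$, a random neighbor of $v$ equals $\phi(b)$ for some surviving $\phi$ with $\phi(a)=v$. Indeed, there are at least $\beta\deg v$ such embeddings, and they are edge-disjoint. We call this event \emph{following $ab$} from $v$. It uses an edge of $G'$ and ends at a $b$-vertex.
\item Let $ab\in E(F)$ with $\dep(a)<\dep(b)$. Then $\phi(a)$ is the ancestor of $\phi(b)$ at depth $\dep(a)$. So $\phi(b)$ determines an edge of the embedding, and hence determines $\phi$. Therefore, there are at least $2\beta M\ge2\beta\eps n$ different $b$-vertices.
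\end{itemize}

We now describe a sequence of moves that reveals an embedding $\psi$ of $F$, with $\psi(a)$ an $a$-vertex for every $a$. Treat each component of $F$ separately. It has an edge, so the second observation lets us sample a $b$-vertex for some $b$ in it. From there, follow a path of $F$ to the top $a$ of the component, and let $\psi(a)$ be the vertex reached.

Continue recursively. Suppose that $K$ is a connected induced subgraph of $F$ with top $a$, and that $\psi(a)$ is defined. For each component $K'$ of $K-a$, with top $b$, take an $a$--$b$ path whose vertices other than $a$ lie in $K'$. Follow it from $\psi(a)$, let $\psi(b)$ be the vertex reached, and recurse on $K'$. This walk lies in $G'$, and all its vertices after the first have depth greater than $\dep(a)$. Hence its top is $\psi(a)$, and $\psi(b)$ is a descendant of $\psi(a)$.

Finally, let $ab\in E(F)$ with $\dep(a)<\dep(b)$. In the recursion, $a$ and $b$ stay together until $a$ becomes the top. So $\psi(b)$ is a descendant of $\psi(a)$. Follow $ba$ from $\psi(b)$. We reach a neighbor of $\psi(b)$ in $G'$ of depth $\dep(a)$. It is an ancestor of $\psi(b)$, and therefore equals $\psi(a)$. Thus the edge $\psi(a)\psi(b)$ exists and has been seen. The coloring makes $\psi$ injective. So the edges seen contain a copy of $F$, and form a witness.

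The whole sequence has at most $\ell+(2\ell)^2+\ell\le6\ell^2$ moves, which is at most $\ln n$ for large $n$. Given the earlier moves, each happens as required with probability at least $\beta\eps/(2\lceil\ln n\rceil)$. One repetition of the local search therefore succeeds with probability at least
\[
\Bigl(\frac{\beta\eps}{2\lceil\ln n\rceil}\Bigr)^{6\ell^2}\ge\exp\bigl(-(\log\log n)^{O(1)}\bigr)\ge n^{-1/8}.
\]
All $\lceil n^{1/4}\rceil$ repetitions fail with probability at most $\exp(-n^{1/8})\le0.01$.
\end{proof}

\section{Conclusion}

We showed that $\Theta(\sqrt n)$ queries are necessary and sufficient to find a forbidden minor in an arbitrary graph that is far from excluding it. The expanding case has polynomial dependence on $h$ and $1/\eps$. The large threshold $n_0$ comes from Section~\ref{sec:local}. We do not know whether $\poly(h/\eps)\sqrt n$ queries suffice for $K_h$-minor-freeness for all $n$.

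A second question concerns time. Our connector is selected using weights that the algorithm does not know, so a separate algorithm has to locate the minor among the edges seen. An efficient selection rule would remove the need for it in the expanding case.

\appendix

\section{Proof of Lemma~\ref{lem:smooth}}\label{app:smooth}

Fix $s\in V_D$, and work on its communicating class under $P$, where $\pi_s$ is positive. Since $g^{-1}\pi_s=\alpha\one_{\{s\}}$, we have $\cE(\ln\pi_s,\pi_s)=\alpha\ln\pi_s(s)\le0$. By~\eqref{eq:form},
\[
\frac{1-\alpha}2\sum_{x,y}P(x,y)\bigl(\pi_s(x)-\pi_s(y)\bigr)\bigl(\ln\pi_s(x)-\ln\pi_s(y)\bigr)
\le-\alpha\sum_x\pi_s(x)\ln\pi_s(x)\le\alpha\ln n .
\]
For positive $a$ and $b$, we have $(a-b)(\ln a-\ln b)\ge4(\sqrt a-\sqrt b)^2$. As $\alpha\le1/2$,
\[
\sum_{x,y\in V_D}P(x,y)\Bigl(\sqrt{\pi_s(x)}-\sqrt{\pi_s(y)}\Bigr)^2\le\alpha\ln n ,
\]
where pairs not contained in the class contribute zero. Sum over $s$ and use $\pi_s(x)=\pi_x(s)$ to obtain
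\[
\sum_{x,y}P(x,y)\,\bigl\|\sqrt{\pi_x}-\sqrt{\pi_y}\bigr\|_2^2\le|V_D|\,\alpha\ln n .
\]
By Cauchy--Schwarz, $\|\pi_x-\pi_y\|_1\le2\|\sqrt{\pi_x}-\sqrt{\pi_y}\|_2$. Since $\sum_{x,y}P(x,y)=|V_D|$, a second application of Cauchy--Schwarz proves the lemma.\qed

\section{Proof of Lemma~\ref{lem:ldd}}\label{app:ldd}

We grow balls with truncated geometric radii, as in~\cite{LS93}. Fix an elimination forest of height at most $t$, and let $q=1/(2a)$. Initially, all vertices are unprocessed. In each round, take a component $C$ of the subgraph induced by the unprocessed vertices, and let $c$ be its top. Draw a geometric random variable on $\{1,2,\dots\}$ with parameter $q$, and let $R$ be the minimum of this variable and $4a^2+1$. Add to $X$ the vertices at distance exactly $R$ from $c$ in $C$. Mark all vertices at distance at most $R$ from $c$ in $C$ as processed. Those at distance less than $R$ form a component of $J-X$ of radius at most $4a^2$.

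Fix a vertex $v$. It lies in $C$ in at most $t$ rounds, because the corresponding tops are distinct vertices on its path to the root. Consider such a round, and let $d$ be the distance from $c$ to $v$ in $C$. If $1\le d\le4a^2$, then $\Pr[R=d]=q\Pr[R\ge d]$, which is $q$ times the probability that $v$ is processed in this round. Otherwise, $\Pr[R=d]\le(1-q)^{4a^2}\le e^{-2a}$. Since $v$ is processed only once and $t\le e^a$,
\[
\Pr[v\in X]\le q+te^{-2a}\le\frac1{2a}+e^{-a}\le\frac1a .
\]
This proves the lemma.\qed

\end{document}
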